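# Configuration spaces over $\mathrm{Bun}_G$ and unipotent orbits at prime times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Frobenius-equivariant stability theorem for the cohomology of configuration spaces of the affine line, with coefficients pulled back from a moduli stack of bundles. We deduce a prime number theorem, with a power saving, for unipotent flows over $\mathbb F_q((1/t))$ when $q$ is fixed, odd and large. In particular, every horocycle orbit on a compact quaternionic quotient equidistributes at prime times. For these spaces, this is the function field form of a conjecture of Margulis.

## 1. Introduction

Homological stability has arithmetic consequences once it is compatible with Frobenius [EVW, CEF]. Hồ [Ho] obtained this compatibility for configuration spaces by working entirely within algebraic geometry, with the factorization methods that Gaitsgory and Lurie [GL] applied to the Tamagawa measure on $\mathrm{Bun}_G$. Configuration spaces of $\mathbb A^1$ count primes of $\mathbb F_q[t]$, and the points of $\mathrm{Bun}_G$ come from a homogeneous space. This paper studies a map from the first space to the second.

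The arithmetic question behind this map is due to Margulis [Mar]: does a unipotent orbit equidistribute when it is sampled only at prime times? Green and Tao [GT] settled the case of nilmanifolds. For horocycle flows, Bourgain, Sarnak and Ziegler [BSZ] proved Möbius disjointness without a rate. Sarnak and Ubis [SU] bounded the limit measures of prime orbits, and Forni, Kanigowski and Radziwiłł [FKR] treated products of two primes. To our knowledge, equidistribution of all prime horocycle orbits was not known on any compact quotient, over any local field. The rigidity theorems in positive characteristic [Moh, EM, MSG] concern full orbits.

### 1.1. The geometric picture

Put $A=\mathbb F_q[t]$, $F=\mathbb F_q(t)$ and $K=\mathbb F_q((1/t))$. A point $x$ of an arithmetic quotient $X=G(K)/\Gamma$ is a bundle on $\mathbb P^1$ with a trivialization at infinity. A unipotent flow $u$ therefore gives a morphism
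$$\mathrm{PConf}_n\,\mathbb A^1\to\mathrm{Bun},\qquad (z_1,\dots,z_n)\mapsto u\Big(\prod_j(t-z_j)\Big)x,$$
where $\mathrm{Bun}$ classifies bundles with a finite level structure. Let $Z_x$ be one of its fibers.

Hecke modifications at a finite place move $x$ in families parametrized by $\mathbb P^1$. We show that such a motion can be undone by perturbing the polynomial without changing the isomorphism class of its scheme of roots. This works outside a locus of codimension proportional to $n$, including on the boundary of a compactification, where the roots may be wildly ramified. Hence the cohomology of $Z_x$ in high degrees is constant along Hecke orbits, and Hecke orbits equidistribute.

### 1.2. Summary of main results

Let $\mathcal P_n$ be the set of monic irreducible polynomials of degree $n$.

**Theorem 1.2.1** (Corollary 5.1.1). *There is an absolute constant $q_0$ such that the following holds for odd $q\ge q_0$. Let $\Gamma\subset\mathrm{SL}_2(K)$ be a congruence lattice in the norm one group of a quaternion division algebra over $F$ that splits over $K$. For every locally constant function $\varphi$ on $X=\mathrm{SL}_2(K)/\Gamma$ there is $\eta>0$ such that, uniformly for all $x\in X$,*
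$$\frac1{|\mathcal P_n|}\sum_{P\in\mathcal P_n}\varphi\left(\begin{pmatrix}1&P\\0&1\end{pmatrix}x\right)=\int_X\varphi+O(q^{-\eta n}).$$

This is a special case of a result in every rank, for flows that need not be horospherical.

**Theorem 1.2.2** (Theorem 4.2.1). *Let $G$ be simply connected and absolutely almost simple over $F$, and let $u$ come from a homomorphism $\mathrm{SL}_2\to G_K$ with $u'(0)\neq0$. Let $\kappa>0$, and let $q$ be odd and large in terms of $\kappa$ and the degrees defining $G$ and $u$. Then the same estimate holds at every $(\kappa,n)$-Diophantine point $x$, uniformly on compact sets. At such points the Möbius function is orthogonal to $\varphi(u(f)x)$ with a power saving.*

The Diophantine condition (Definition 2.1.1) says that the orbit segment does not nearly fix a rational subspace of height below $q^{\kappa n}$. Conditions of this kind appear in effective equidistribution theorems for continuous time [LMY]. The geometric input is the following.

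**Theorem 1.2.3** (Theorem 3.4.1). *If $x$ is $(\kappa,n)$-Diophantine and $x'$ is a Hecke neighbor of $x$, then $H^j_c(Z_x)\simeq H^j_c(Z_{x'})$ for $j>(2-\delta)n+O(1)$, compatibly with $S_n$ and Frobenius. The constant $\delta>0$ does not depend on $q$.*

**Remark 1.2.4.** Our results do not cover small $q$. On spaces with proper periodic orbits, such as $\mathrm{SL}_2(K)/\mathrm{SL}_2(A)$, they do not cover points that are very well approximated by those orbits.

**Remark 1.2.5.** Bounding the support of vanishing cycles in order to count points goes back to Katz [K1]. It was applied to primes by Sawin [Saw], and Sawin and Shusterman [SS] studied trace functions at primes. Shende and Tsimerman [ST] related equidistribution on $\mathrm{Bun}_2$ to stabilization of cohomology. Our Lemma 3.2.1 adapts Tougeron's implicit function argument [Tou].

### 1.3. Contents

§2 introduces the spaces and the Hecke families. §3 proves the stability theorem. §4 turns it into a point count, and §5 gives the applications. The appendix contains two general estimates.

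### 1.4. Conventions and notation

**1.4.1.** Let $k=\mathbb F_q$ have odd characteristic $p$. Put $\pi=1/t$ and $O=k[[\pi]]$, with $|t|=q$. We keep the notation $O$ and $|\cdot|$ after extending $k$. Cohomology is taken over $\bar k$ with coefficients in $\mathbb Q_2$.

**1.4.2.** Let $G\subset\mathrm{SL}_d$ be a simply connected, absolutely almost simple $F$-group of dimension $b$, with Lie algebra $\mathfrak g$. Let $\Gamma\subset G(F)$ be a congruence subgroup. We give $X=G(K)/\Gamma$ its invariant probability measure.

Fix $\rho:\mathrm{SL}_2\to G_K$ with $N=d\rho\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)\ne0$. Elements of $\mathrm{SL}_2$ act through $\rho$. Put $u(s)=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$ and $a=\mathrm{diag}(t,t^{-1})$. Let $D$ bound $d$, the number and degrees of equations defining $G$, and the degrees of the entries of $\rho$.

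**1.4.3.** Fix $0<\kappa\le1$. The constants $\alpha,\delta,C$ depend only on $D$ and $\kappa$. Constants implicit in $O(1)$ and $\ll$ may depend on all fixed data, including $q$, but not on $n$, on $x$, or on an extension of $k$. We assume throughout that $n$ is large.

## 2. Lattices and bundles

### 2.1. Diophantine points

Fix a $\Gamma$-stable $A$-lattice $\Lambda\subset\mathfrak g^*(F)$ and a sup norm on $\mathfrak g^*(K)$. For $x=g\Gamma$ put $\Lambda_x=g\Lambda$. The covolume $\|\Delta\|$ of a submodule $\Delta$ is the norm of a generator of its top exterior power. Note that $\|\Lambda_x\|$ does not depend on $x$.

**Definition 2.1.1.** The point $x$ is *$(\kappa,n)$-Diophantine* if every primitive submodule $0\ne\Delta\subsetneq\Lambda_x$ satisfies
$$\sup_{|s|\le q^n}\|u(s)\Delta\|\ge q^{\kappa n}.$$

Changing $\Lambda$ or the norm, or shrinking $\Gamma$, changes covolumes by bounded factors. We absorb these by halving $\kappa$.

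### 2.2. The stack of bundles

**2.2.1.** Choose a smooth affine model $\mathcal G$ of $G$ over $\mathbb P^1$ such that $\mathcal G(A)\subset\Gamma\cap\mathrm{SL}_d(A)$ and $\rho$ extends over $O$. To construct one, extend $A^d$ to a vector bundle $\mathcal V$ using an $\mathrm{SL}_{2,O}$-stable lattice. Take the closure of $G$ in a principal congruence subgroup scheme of $\mathrm{SL}(\mathcal V)$, and apply group smoothening [BLR, §7.1]. From now on $\Gamma=\mathcal G(A)$ and $\Lambda=\mathrm{Lie}(\mathcal G)^*(A)$.

Fix $r\ge1$ and put $K_r=\ker(\mathcal G(O)\to\mathcal G(O/\pi^r))$. Let $\mathrm{Bun}$ classify $\mathcal G$-torsors trivialized modulo $\pi^r$. It is a smooth algebraic stack [Hei, Prop. 1]. Gluing at infinity attaches a point of $\mathrm{Bun}$ to each $x=g\Gamma$. The isomorphisms from $g\Gamma$ to $z\Gamma$ correspond to the $\gamma\in\Gamma$ with $g\gamma\in K_rz$.

Fix $z\in G(K)$, and let $\varphi_z(x)$ be the number of these isomorphisms. As $r$ and $z$ vary, the $\varphi_z$ span the locally constant functions of compact support.

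**2.2.2.** By Serre duality, a cotangent vector to $\mathrm{Bun}$ at $x$ has the form $\xi\,dt$, with $\xi\in\Lambda_x$ and $|\xi|\le q^{O(1)}$. Its value on the deformation given by $Y\in\mathfrak g(K)$ is $\mathrm{Res}_\infty\,\xi(Y)\,dt$. The same holds for any torsor over $\bar k$ trivialized on the formal disc at infinity, with $\Lambda_x$ replaced by its module of coadjoint sections over $\mathbb A^1$.

### 2.3. Hecke families

**2.3.1.** Choose a finite place $v=(\varpi)$ where $\mathcal G$ is a split Chevalley group, and put $\Gamma_v=\mathcal G(A[1/\varpi])$. Strong approximation [Pr] gives
$$X=\mathcal G(O_v)\backslash\big(G(K)\times G(F_v)\big)/\Gamma_v,\qquad K_r\backslash X=\mathcal G(O_v)\backslash G(F_v)/(\Gamma_v\cap K_r).$$
For $x=[g,1]$, a root homomorphism $\iota:\mathrm{SL}_2\to\mathcal G_{O_v}$ and $g_v\in\mathcal G(O_v)$, put
$$x(\tau)=[g,\ \iota(u(\tau/\varpi))\,g_v].$$
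Schubert varieties of $\mathrm{SL}_2$ are projective. So this extends to a family of torsors indexed by $\tau\in\mathbb P^1_k$, trivialized on the formal disc at infinity. For a fixed integer $c$ and every $\tau\in\mathbb P^1(\bar k)$,
$$\varpi^c\Lambda_x\otimes\bar k\subset\Lambda_{x(\tau)}\subset\varpi^{-c}\Lambda_x\otimes\bar k.\tag{2.3.2}$$
We have $x(0)=x$, and we call $x(1)$ a *neighbor* of $x$. The neighbors of $g\Gamma$ have the form $g\gamma\Gamma$, with $\gamma$ in a fixed finite subset of $\Gamma_v$.

**2.3.3.** Let $T$ be the Markov operator that stays put with probability $1/2$, and otherwise moves to the neighbor given by uniformly random $\iota$ and $g_v$. It commutes with $G(K)$. The double cosets defining it are symmetric and generate $G(F_v)$.

Bekka and Lubotzky [BL] proved that $L^2_0$ of the quotient of a simple algebraic group over a local field by any lattice has no almost invariant vectors. Hence $T$ has norm $\lambda<1$ on $L^2_0(K_r\backslash X)$.

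### 2.4. A compactification

Let $\mathrm{Sym}$ be the space of monic polynomials of degree $n$. The additive group $V$ of polynomials of degree less than $n$ acts on it by translation.

Let $\mathcal Y$ be the projective variety of $O$-lattices of determinant one lying between $\pi^nO\oplus O$ and $O\oplus t^nO$. By Hermite normal form it is the union of the cells
$$\mathcal Y_i=\{\text{row span of }a^{-i}u(s)\ :\ s\in t^{n+i}O/t^{2i}O\}\simeq\mathbb A^{n-i},\qquad 0\le i\le n.$$
We always represent $s$ by a polynomial divisible by $t^{2i+1}$.

The map $f\mapsto(\text{row span of }u(f),\ f(0))$ is a $V$-equivariant locally closed embedding of $\mathrm{Sym}$ in $\mathcal Y\times\mathbb P^1$. Let $\overline{\mathrm{Sym}}$ be its closure. The fibers of $\overline{\mathrm{Sym}}\to\mathcal Y$ have dimension at most one.

## 3. Homological stability

In this section $x$ is $(\kappa,n)$-Diophantine. Put
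$$R=\lfloor\kappa n/4b\rfloor,\qquad w=\lfloor\delta n\rfloor,$$
where $\delta\le1/100$ is small in terms of $D$ and $\kappa$. Let $V'\subset V$ consist of the polynomials of degree less than $\lfloor n/2\rfloor$.

### 3.1. Two exceptional loci

Let $i\le w$. The first locus concerns the bundle, and the second concerns the roots.

Call $s\in\mathcal Y_i(\bar k)$ *resonant* if some nonzero $\xi\in u(s)(\Lambda_x\otimes\bar k)$ satisfies
$$|\xi|\le q^{R/4}\qquad\text{and}\qquad\mathrm{dist}(\xi(N),\bar k[t])\le q^{-n/3}.$$
This is a rank condition on a linear system defined over $k$.

**Lemma 3.1.1.** *The resonant locus has codimension at least $w$ in $\mathcal Y_i$.*

*Proof.* Give $\Lambda_x\oplus A$ the norm
$$\|(\xi,h)\|'=\max\big(q^{-R}|\xi|,\ q^{bR}|\xi(N)+h|\big).$$
The flow acts on $\xi$ and preserves $\xi(N)+h$. We claim that $\sup_{|s|\le q^n}\|u(s)\Delta'\|'\gg1$ for every nonzero primitive submodule $\Delta'$. Let $\Delta$ be the saturation of the projection of $\Delta'$ to $\Lambda_x$.

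- If $(0,1)\in\Delta'$, then $\|u(s)\Delta'\|'\ge\|u(s)\Delta\|$, which suffices.
- If the projection is injective and $\Delta\ne\Lambda_x$, the supremum is at least $q^{\kappa n-bR}\ge1$.
- Otherwise $\Delta'$ is the kernel of a primitive form $\xi(Y)+eh$, with $Y\in\Lambda_x^\vee$ and $0\ne e\in A$. Then
$$\|u(s)\Delta'\|'\asymp\max\big(q^R|u(s)Y-eN|,\ q^{-bR}|e|\big).$$
This suffices if $Y=0$ or $|e|\ge q^{bR}$. In the remaining case, Definition 2.1.1 applied to $Y^\perp$ gives $\sup|u(s)Y|\gg q^{\kappa n}$, which dominates $|eN|$.

By Theorem A.1.1 there is $s_0$ with $|s_0|\le q^n$ at which all nonzero vectors have norm at least $q^{-O(1)}$. An $A$-lattice has an orthogonal basis, which stays orthogonal over any finite extension $k'/k$. So, after rescaling by $t^{O(1)}$, the hypothesis of Theorem A.1.1 holds over $k'$ on the ball $t^{n+i}O$.

If $s\in\mathcal Y_i(k')$ is resonant, we can choose $\xi$ over $k'$. Changing $s$ by an element of $t^{2i}O$ multiplies $|\xi|$ by at most $q^{4Dw+O(1)}\le q^{R/4}$. So every point of $s+t^{2i}O$ has a nonzero vector of norm at most $q^{-R/2}$. The proportion of resonant points in $\mathcal Y_i(k')$ is therefore at most $|k'|^{O(1)-\alpha R/2}$. The Lang–Weil estimate finishes the proof. ∎

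**Lemma 3.1.2.** *Suppose $s\in\mathcal Y_i(\bar k)$ is not resonant. Let $0\ne Q\in\bar k[t]$ have degree at most $44w$, and let $\tau\in\mathbb P^1(\bar k)$. Then the map*
$$V'\to\mathrm{Bun},\qquad f_2\mapsto a^{-i}u(s+Qf_2)\,x(\tau)$$
*is smooth at $0$.*

*Proof.* Otherwise a nonzero cotangent vector $\xi_0\,dt$ kills $t^{-2i}Qf_2N$ for every $f_2\in V'$. Since $(a^i\xi_0)(N)=t^{-2i}\xi_0(N)$, the coefficients of $t^{-1},\dots,t^{-\lfloor n/2\rfloor}$ in $Q\cdot(a^i\xi_0)(N)$ vanish.

Put $\xi=\varpi^cQ\,a^i\xi_0$. By (2.3.2) it lies in $u(s)(\Lambda_x\otimes\bar k)$. It has norm at most $q^{(44+2D)w+O(1)}$, and $\xi(N)$ is within $q^{-n/2+O(1)}$ of a polynomial. So $s$ is resonant. ∎

For polynomials $B$ and $\beta$, write $\mathrm{Wr}=\beta B'-\beta'B$. Call $s\in\mathcal Y_i(\bar k)$ *regular* if the following hold whenever $\deg(B-s)\le2i$, $\beta\ne0$, $\deg\beta\le i$ and $\epsilon\in\bar k$:

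(a) $\deg\mathrm{Wr}\ge n-10w$;

(b) $\mathrm{Wr}$ has at most $10w$ zeros, counted with multiplicity, at the roots of $\epsilon B+\beta$.

**Lemma 3.1.3.** *The non-regular locus has codimension at least $w$ in $\mathcal Y_i$.*

*Proof.* Fix $(\beta,\epsilon)$, and let $B$ range over all polynomials of degree at most $n+i$. We use $\mathrm{Wr}=\beta^2(B/\beta)'$.

The coefficients of $t^j$ in $B/\beta$, for $n-10w<j\le n$, are independent linear forms in $B$. If (a) fails, those with $p\nmid j$ vanish. This imposes at least $5w$ conditions.

Suppose (a) holds and (b) fails. Choose roots $\zeta$ of $\epsilon B+\beta$ and integers $o_\zeta\ge1$ with sum $10w$, such that $\mathrm{ord}_\zeta\mathrm{Wr}\ge o_\zeta$. Put $e_\zeta=\mathrm{ord}_\zeta\beta$ and expand $B/\beta=\sum_jb_j(t-\zeta)^j$. Then
$$jb_j=0\qquad\text{for }-e_\zeta\le j\le o_\zeta-2e_\zeta.$$
This gives at least $(o_\zeta-e_\zeta)/2$ conditions. If $e_\zeta>0$, there are finitely many choices of $\zeta$. If $e_\zeta=0$, the extra condition $\epsilon b_0+1=0$ compensates for the choice of $\zeta$. Conditions at different points are independent, since they involve jets of total length at most $20w\le n$. So the codimension is at least $(10w-i)/2$.

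Varying $(\beta,\epsilon)$ and forgetting the lowest $2i+1$ coefficients of $B$ loses at most $3i+3$. What remains is at least $3w/2-3\ge w$. ∎

### 3.2. Roots near the boundary

Let $y\in\overline{\mathrm{Sym}}(\bar k)$ lie over a regular point $s\in\mathcal Y_i$, with $i\le w$. Let $\Omega$ be an algebraic closure of $\bar k(\mathrm{Sym})$, and let $f_0\in\Omega[t]$ be the generic polynomial. Let $\mathcal O\subset\Omega$ be a valuation ring centered at $y$, with residue field $\bar k$. A bar denotes reduction.

The preimage of $\mathrm{Sym}$ in $\operatorname{Spec}\mathcal O$ is $\operatorname{Spec}\mathcal O^\circ$, where $\mathcal O^\circ$ is generated over $\mathcal O$ by the coefficients of $f_0$. The lattice defined by the $\mathcal O$-point of $\mathcal Y$ is free over the local ring $\mathcal O[[\pi]]$. Choosing a basis gives
$$u(f_0)=\sigma h,\qquad\sigma\in\mathrm{SL}_2(\mathcal O^\circ[[\pi]]),\quad h\in\mathrm{SL}_2(\mathcal O((\pi))),\quad\bar h=a^{-i}u(s).$$

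Let $E$ and $E'$ be the henselian local rings of $V_{\mathcal O}$ and $(V\times V')_{\mathcal O}$ at the origin of the closed fiber. Let $f_1\in V$ and $f_2\in V'$ be the universal polynomials, and put $f=f_0+f_1$.

**Lemma 3.2.1.** *There is $Q\in E[t]$, with $\bar Q\ne0$ and $\deg Q\le44w$, such that $f$ and $\tilde f=f+Qf_2$ have isomorphic schemes of roots over $E'\otimes_{\mathcal O}\mathcal O^\circ$.*

*Proof.* **Step 1: the shape of $f_0$.** The first row $(h_1,h_2)$ of $h$ reduces to $(\pi^i,\pi^is)$, and it satisfies
$$h_1\in\mathcal O[[\pi]],\qquad h_2-h_1f_0\in\Omega[[\pi]].$$
These properties persist when $h_1$ is truncated modulo $\pi^{n+1}$. The truncation factors as a monic polynomial in $\pi$ reducing to $\pi^i$, times a polynomial reducing to $1$. The second factor is a unit of $\mathcal O[[\pi]]$.

Let $P\in\mathcal O[t]$ be $t^i$ times the first factor. Then $\deg P\le i$ and $\bar P=1$. The coefficients of $Pf_0$ in degrees above $i$ are integral, and they reduce to those of $s$. Hence
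$$Pf_0=B_0+\epsilon^{-1}\beta,$$
with $B_0,\beta\in\mathcal O[t]$, $\deg\beta\le i$, $\bar\beta\ne0$, $0\ne\epsilon\in\mathcal O$ and $\deg(\bar B_0-s)\le i$. (If $Pf_0$ is integral, take $\epsilon=\beta=1$.) The element $\epsilon$ is a unit in $\mathcal O^\circ$. Put $B=B_0+Pf_1\in E[t]$, so that $Pf=B+\epsilon^{-1}\beta$.

By Gauss's lemma $\epsilon f\in E[t]$. Its reduction $\bar\epsilon\bar B+\bar\beta$ is nonzero by (a). As a binary form of degree $n$, it defines a finite flat subscheme $S\subset\mathbb P^1_{E'}$. Over $\mathcal O^\circ$ this is the scheme of roots of $f$.

**Step 2: the choice of $Q$.** Regard $\mathrm{Wr}=\beta B'-\beta'B$ as a binary form of degree $n+2i-1$ over $E$. By Hensel's lemma, split off the factor $W$ supported at infinity and at the closed points of $S$. By (a) and (b), its degree $\omega$ as a form is at most $22w$.

Put $Q=W^2$ and $\tilde B=B+PQf_2$. Then $\epsilon\tilde f$ defines a finite flat scheme $\tilde S$ with the same closed fiber as $S$. Since $E'$ is henselian, it suffices to identify $S$ and $\tilde S$ at each closed point.

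**Step 3: a finite point.** Let $\mathcal R$ be the henselian local ring of $\mathbb P^1_{E'}$ at that point. We look for $t'=t+W(t)\theta$, with $\theta\in\mathcal R$, such that
$$\beta(t)\tilde B(t')-B(t)\beta(t')=0.\tag{3.2.2}$$
Expand in $\theta$, and note that $W(t)$ divides $W(t')$. The left side is $W(t)^2$ times a polynomial in $\theta$ over $\mathcal R$. That polynomial has constant term $\beta Pf_2$. Its linear coefficient is congruent to the unit $\mathrm{Wr}/W$ modulo the coefficients of $f_2$. Hensel's lemma gives a solution $\theta\in\beta Pf_2\,\mathcal R$.

In particular $\beta(t')/\beta(t)$ and $P(t')/P(t)$ are units. By (3.2.2),
$$P(t')\tilde f(t')=\frac{\beta(t')}{\beta(t)}\,P(t)f(t).$$
So $\epsilon\tilde f(t')$ is a unit multiple of $\epsilon f(t)$. The substitution $t\mapsto t'$ therefore gives a map between the local algebras of $\tilde S$ and $S$. These algebras are finite and free, and the map is the identity on the closed fiber. Hence it is an isomorphism.

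**Step 4: the point at infinity.** Give $B$ and $\tilde B$ formal degree $n+i$, give $\beta$ and $P$ formal degree $i$, and give $f_2$ formal degree $n-2\omega$. For $H$ of formal degree $e$, write $H^*=\pi^eH$. This is regular at infinity.

Now put $t'=t(1+W^*\theta)$, and multiply (3.2.2) by $\pi^{n+2i}$. The result is $(W^*)^2$ times a polynomial in $\theta$ over the local ring at infinity. Its constant term is $\beta^*P^*f_2^*$, and its linear coefficient is congruent to the unit $\mathrm{Wr}^*/W^*$. The rest of Step 3 applies unchanged. ∎

### 3.3. Local acyclicity

Fix a Hecke family $x(\tau)$. Let $\mathcal Z$ be the scheme classifying a point of $\mathrm{PConf}_n\,\mathbb A^1$ with polynomial $f$, a point $\tau\in\mathbb P^1$, and an isomorphism $u(f)x(\tau)\simeq z$ in $\mathrm{Bun}$. Its fiber over $\tau$ is $Z_{x(\tau)}$. Let $\mathcal H$ be the $!$-pushforward of the constant sheaf along $\mathcal Z\to\overline{\mathrm{Sym}}\times\mathbb P^1$.

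**Proposition 3.3.1.** *Suppose $y\in\overline{\mathrm{Sym}}(\bar k)$ lies over a regular, non-resonant point of $\mathcal Y_i$, with $i\le w$. Then for every $\tau_0\in\mathbb P^1(\bar k)$, the vanishing cycles of $\mathcal H$ relative to $\mathbb P^1$ are zero at $(y,\tau_0)$.*

*Proof.* Take $\mathcal O$ as in §3.2 and $Q$ as in Lemma 3.2.1. On an étale neighborhood of $(0,0,\tau_0)$ in $(V\times V'\times\mathbb P^1)_{\mathcal O}$, consider the maps
$$m_1(f_1,f_2,\tau)=(f_1+Qf_2,\ \tau),\qquad m_2(f_1,f_2,\tau)=\big(f_1,\ h\,u(f_1+Qf_2)\,x(\tau),\ \tau\big).$$
The target of $m_2$ is $U\times\mathrm{Bun}\times\mathbb P^1$, where $U$ is an étale neighborhood of the origin in $V_{\mathcal O}$. The map $m_1$ is smooth at the base point, since it is the identity on $f_2=0$. The map $m_2$ is smooth there by Lemma 3.1.2.

Pull $\mathcal Z$ back along $m_1$ followed by the action of $V$ on the $\mathcal O$-point of $\overline{\mathrm{Sym}}$. The result lives over $\mathcal O^\circ$. It classifies a numbering of the roots of $\tilde f$, which must be distinct, and an isomorphism
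$$\sigma\cdot h\,u(f_1+Qf_2)\,x(\tau)\simeq z.$$
By Lemma 3.2.1 we may number the roots of $f$ instead. So this scheme is the pullback under $m_2$ of an object over $U\times\mathrm{Bun}$, which does not depend on $\tau$.

All these data are of finite presentation. They therefore descend from $\mathcal O$ to a finitely generated subalgebra, whose spectrum $M$ maps to $\overline{\mathrm{Sym}}$. After shrinking $M$, both maps are smooth along $M\times\{(0,0,\tau_0)\}$. This description is stable under any finite type base change $M'\to M$.

Constant families have no vanishing cycles [De1, Th. finitude, 2.16], and vanishing cycles commute with smooth pullback. Hence the pullback of $\mathcal H$ to $M'\times V\times\mathbb P^1$ by the action map has no vanishing cycles along $M'\times\{0\}\times\{\tau_0\}$.

The space of valuations of $\Omega$ centered at $y$ is quasi-compact, and every point specializes to one with residue field $\bar k$. So finitely many $M$ cover it. Choose a projective surjection $\tilde Y\to\overline{\mathrm{Sym}}$ dominating compactifications of these $M$. Every point over $y$, in every fiber power of $\tilde Y$, has a neighborhood mapping to one of them.

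By proper base change and cohomological descent, the pullback of $\mathcal H$ to $\overline{\mathrm{Sym}}\times V\times\mathbb P^1$ has no vanishing cycles at $(y,0,\tau_0)$. The action map is smooth, so the proposition follows. ∎

### 3.4. The stability theorem

**Theorem 3.4.1.** *Let $x$ be $(\kappa,n)$-Diophantine, and let $x'$ be a neighbor of $x$. For $j>(2-\delta)n+O(1)$ there is an isomorphism $H^j_c(Z_x)\simeq H^j_c(Z_{x'})$ compatible with $S_n$ and Frobenius.*

*Proof.* Let $e$ be the dimension of the automorphism group of $z$ in $\mathrm{Bun}$. Then $\mathcal H$ lies in degrees $[0,2e]$. Nearby cycles are right exact for the perverse $t$-structure [BBD, §4.4], so the vanishing cycles at any $\tau_0$ lie in ${}^pD^{\le n+2e}$.

The cells $\mathcal Y_i$ with $i>w$ have dimension less than $n-w$. By Proposition 3.3.1 and Lemmas 3.1.1 and 3.1.3, the vanishing cycles are therefore supported in dimension at most $n+1-w$. So their cohomology is zero in degrees above $2n+2e+1-w$.

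Since $\overline{\mathrm{Sym}}$ is proper, the sheaf $R^j(\mathcal Z\to\mathbb P^1)_!\mathbb Q_2$ is lisse for $j>2n+2e+2-w$. A lisse sheaf on $\mathbb P^1_{\bar k}$ is constant. Its global sections thus map isomorphically to its stalks at $0$ and $1$, and both maps are equivariant. ∎

## 4. Counting points

### 4.1. Comparison of neighbors

Let $\psi$ be either the indicator function of $\mathcal P_n$ or the Möbius function $\mu$. Put
$$\Sigma(x)=\sum_{f\in\mathrm{Sym}(k)}\psi(f)\,\varphi_z(u(f)x).$$

**Proposition 4.1.1.** *Let $q\ge q_0(D,\kappa)$. Suppose $x=g\Gamma$ is $(\kappa,n)$-Diophantine and the entries of $g$ have size at most $q^n$. Then every neighbor $x'$ satisfies*
$$|\Sigma(x)-\Sigma(x')|\ll q^{(1-\delta/4)n}.$$

*Proof.* For squarefree $f$, define $c_i(f)$ by
$$\prod_{P\mid f}(1-T^{\deg P})=\sum_ic_i(f)T^i.$$
Then $\mu=c_n$ and $1_{\mathcal P_n}=-\frac1n\sum_iic_i$. It therefore suffices to treat each $c_i$, extended by zero. Let $\Sigma_{i,m}(x)$ be the corresponding sum over $\mathbb F_{q^m}$. We compute it in two ways.

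First, $(-1)^ic_i$ is the character of $\bigwedge^i\mathbb Q_2^n$ evaluated at Frobenius. So $(-1)^i\Sigma_{i,m}(x)$ is the alternating trace of $\mathrm{Frob}^m$ on $(H_c^*(Z_x)\otimes\bigwedge^i\mathbb Q_2^n)^{S_n}$. By Theorem 3.4.1 and Deligne's bound on weights [De2],
$$\Sigma_{i,m}(x)-\Sigma_{i,m}(x')=\sum_\vartheta n_\vartheta\,\vartheta^m,\qquad n_\vartheta\in\mathbb Z,\quad|\vartheta|\le q^{n-\delta n/2+O(1)},\tag{4.1.2}$$
with the $\vartheta$ distinct.

Second, $c_i(f)=\sum\mu(f_1)$, where the sum is over monic factorizations $f=f_1f_2$ with $\deg f_1=i$. Pellet's formula gives $\mu(f_1)=(-1)^i\chi(\operatorname{disc}f_1)$, where $\chi$ is the quadratic character. These factorizations form a smooth affine variety, with equations
$$f=f_1f_2,\qquad h_1f+h_2f'=1,\qquad \deg h_1<n-1,\quad\deg h_2<n.$$

Adjoin the coefficients of a matrix $\gamma$, and impose $\gamma\in\mathcal G(\mathbb F_{q^m}[t])$ and $u(f)g\gamma z^{-1}\in K_r$. The entries of $\gamma$ then have degree at most $Cn+O(1)$. The conditions consist of:

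- the equations of $G$;
- the vanishing of the Laurent coefficients of $u(f)g\gamma z^{-1}$ above a fixed degree;
- a fixed system of equations in boundedly many further Laurent coefficients, and in the residue of $\gamma$ modulo a fixed polynomial.

The last system exists because $\mathcal G$ is of finite type and is closed in $\mathrm{SL}_d$ away from finitely many places. It becomes quadratic after adding $O(1)$ variables. In total there are at most $Cn+O(1)$ variables and equations, of degree at most $D+2$.

By Lemma A.2.1, $\Sigma_{i,m}(x)$ is a signed sum of $O(C^n)$ $m$-th powers of fixed numbers, after enlarging $C$. The same holds for $x'$. The sequences $m\mapsto\vartheta^m$ are linearly independent, so $\sum|n_\vartheta|\ll C^n$ in (4.1.2). Take $m=1$, and choose $q_0$ with $q_0^{\delta/4}\ge2C$. ∎

### 4.2. The prime number theorem

**Theorem 4.2.1.** *Let $q\ge q_0(D,\kappa)$ be odd. Let $\varphi$ be locally constant with compact support, and let $X_0\subset X$ be compact. There is $\eta>0$ such that every $(\kappa,n)$-Diophantine $x\in X_0$ satisfies*
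$$\sum_{P\in\mathcal P_n}\varphi(u(P)x)=|\mathcal P_n|\int_X\varphi+O(q^{(1-\eta)n}),\qquad\sum_{f\in\mathrm{Sym}(k)}\mu(f)\,\varphi(u(f)x)=O(q^{(1-\eta)n}).$$

*Proof.* We may assume $\varphi=\varphi_z$. Put $j=\lfloor\eta_1n\rfloor$ with $\eta_1>0$ small. By §2.3.1, every point within $j$ steps of $x$ is $(\kappa/2,n)$-Diophantine and has a representative with entries of size at most $q^n$. Proposition 4.1.1, applied with $\kappa/2$, gives
$$\Sigma(x)=(T^j\Sigma)(x)+O(nq^{(1-\delta/4)n}).$$
Since $T$ commutes with the flow,
$$(T^j\Sigma)(x)=\sum_f\psi(f)\,(T^j\varphi)(u(f)x).$$

For $y\in X$, let $\ell(y)$ be the length of a shortest nonzero vector of $\Lambda_y$. The stabilizer of $y$ in $K_r$ acts on $\Lambda_y$ with kernel of bounded order. It sends each vector of an orthogonal basis to a lattice vector of norm $\ll\ell(y)^{1-b}$. So the stabilizer has order $\ll\ell(y)^{-b^3}$, and $K_ry$ has measure $\gg\ell(y)^{b^3}$. By §2.3.3,
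$$\Big|T^j\varphi(y)-\int_X\varphi\Big|\ll\lambda^j\,\ell(y)^{-b^3/2}.$$

For small $\eta_2>0$, the right side is exponentially small in $n$ whenever $\ell(y)\ge q^{-\eta_2n}$. Theorem A.1.1, applied to $\Lambda_x$, shows that $y=u(f)x$ fails this condition for only $O(q^{(1-\alpha\eta_2)n})$ polynomials $f$. Here we use that $\ell$ changes by bounded factors under $u(O)$. For those $f$ we use $|T^j\varphi|\le\sup|\varphi|$. Therefore
$$\Sigma(x)=\sum_f\psi(f)\int_X\varphi+O(q^{(1-\eta)n}).$$
Finally, $\sum_f\mu(f)=0$ for $n\ge2$. ∎

## 5. Consequences

### 5.1. Horocycle flows

**Corollary 5.1.1.** *Theorem 1.2.1 holds, together with the corresponding estimate for the Möbius function.*

*Proof.* The space $X$ is compact, and $D$ is an absolute constant. It suffices to show that every $x$ is $(1/2,n)$-Diophantine for large $n$, uniformly in $x$.

Both $\mathfrak g^*$ and $\bigwedge^2\mathfrak g^*$ are isomorphic to $\mathfrak g$. So a proper nonzero primitive submodule is represented by a matrix $Y=\left(\begin{smallmatrix}y_1&y_2\\y_3&-y_1\end{smallmatrix}\right)$. Its determinant is the reduced norm of a nonzero element of a fixed lattice in a division algebra. Hence $|\det Y|\gg1$.

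Put $M=\sup_{|s|\le q^n}|u(s)Y|$. The upper right entry of $u(s)Y$ is $y_2-2sy_1-s^2y_3$, so
$$|y_2|\ll M,\qquad|y_1|\ll q^{-n}M,\qquad|y_3|\ll q^{-2n}M.$$
Thus $1\ll|\det Y|\ll q^{-2n}M^2$, which gives $M\gg q^n$. ∎

### 5.2. Algebraic points

**Corollary 5.2.1.** *Let $x=g\Gamma$. Suppose $\mathrm{Ad}(g^{-1})N$ is defined over a subfield $F'\subset K$ of degree $e$ over $F$, and preserves no proper nonzero subspace of $\mathfrak g^*$ defined over $F$. If $q\ge q_0(D,e)$ is odd, then both estimates of Theorem 4.2.1 hold at $x$ as $n\to\infty$.*

*Proof.* Let $\mathbf v$ generate the top exterior power of a proper nonzero primitive submodule of $\Lambda$. By hypothesis $\mathrm{Ad}(g^{-1})N$ does not kill $\mathbf v$. Liouville's inequality gives $|Ng\mathbf v|\gg|\mathbf v|^{1-e}$. Hence
$$\sup_{|s|\le q^n}|u(s)g\mathbf v|\gg\max\big(|\mathbf v|,\ q^n|\mathbf v|^{1-e}\big)\ge q^{n/e}.$$
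So $x$ is $(1/2e,n)$-Diophantine for large $n$. ∎

### 5.3. A simple example

Take $G=\mathrm{SL}_2$, $\Gamma=\mathrm{SL}_2(A)$ and $g=\left(\begin{smallmatrix}0&-1\\1&\theta\end{smallmatrix}\right)$, where $\theta\in K$ is a quadratic irrational. Corollary 5.2.1 applies.

The bundle attached to $u(P)g$ is nontrivial exactly when $|P\{h\theta\}-h|<1$ for some nonzero $h\in A$, where $\{\cdot\}$ denotes the fractional part. The trivial bundle has measure $1-1/q$. So for large odd $q$, this inequality is solvable for a proportion $1/q+O(q^{-\eta n})$ of the primes $P$ of degree $n$.

## Appendix A. Two estimates

### A.1. Quantitative non-divergence

The following is the Kleinbock–Margulis estimate [KM], in the general form of [KT, §6]; see also [Gh]. Uniformity in the field follows from [KT, §§1.1, 1.7 and Lemma 2.4]. There the Besicovitch constant is $1$, the Federer constant is at most $3|k'|$, and polynomials are good with constants depending only on their degree.

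**Theorem A.1.1.** *Given $b'$ and $D'$, there are $C,\alpha>0$ with the following property. Let $k'$ be a finite field and $K'=k'((\pi))$. Let $M:K'\to\mathrm{GL}_{b'}(K')$ be polynomial of degree at most $D'$, and let $B\subset K'$ be a ball. Suppose $\sup_{s\in B}\|M(s)\Delta\|\ge1$ for every nonzero primitive $\Delta\subset k'[t]^{b'}$. Then for $j\ge0$, the proportion of $s\in B$ for which $M(s)k'[t]^{b'}$ has a nonzero vector of norm at most $|t|^{-j}$ is at most $|k'|^{C-\alpha j}$.*

### A.2. Betti numbers

The next proof is the argument of Katz [K3], with a quadratic twist.

**Lemma A.2.1.** *Let $Z\subset M\subset\mathbb A^N$ be closed subschemes over $k$, with $M$ smooth and equidimensional. Suppose they are defined by $r$ equations in total, of degree at most $e$. Let $\mathcal L$ be a rank one local system on $M$ with monodromy in $\{\pm1\}$. Then $\sum_j\dim H_c^j(Z,\mathcal L)\le C_e^{N+r}$.*

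*Proof.* By excision, Mayer–Vietoris and duality, it suffices to bound the total Betti number $b(M')$ of $\mathcal L$ on each of the at most $2^r$ open sets $M'\subset M$ where some of the equations of $Z$ are inverted. Each $M'$ is smooth and affine, and needs at most $r$ extra variables.

For a general hyperplane $H$, the section $M'\cap H$ is smooth, and restriction to it is injective on cohomology below degree $\dim M'$ [K2, Cor. 3.4.1]. With Artin vanishing this gives
$$b(M')\le|\chi(M',\mathcal L)|+2b(M'\cap H).$$
The $\mathbb Z_2$-form of $\mathcal L$ is trivial modulo $2$, so $\chi(M',\mathcal L)=\chi(M')$. By Bombieri [Bom], a variety given by $r'$ equations of degree at most $e'$ in $N'$ variables has $|\chi|\le(4e'+9)^{N'+r'}$. Induction on the dimension finishes the proof. ∎

## References

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

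[BL] B. Bekka, A. Lubotzky, *Lattices with and lattices without spectral gap*, Groups Geom. Dyn. 5 (2011).

[BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron models*, Springer, 1990.

[Bom] E. Bombieri, *On exponential sums in finite fields, II*, Invent. Math. 47 (1978).

[BSZ] J. Bourgain, P. Sarnak, T. Ziegler, *Disjointness of Moebius from horocycle flows*, Dev. Math. 28 (2013).

[CEF] T. Church, J. Ellenberg, B. Farb, *Representation stability in cohomology and asymptotics for families of varieties over finite fields*, Contemp. Math. 620 (2014).

[De1] P. Deligne, *Cohomologie étale (SGA 4½)*, Lecture Notes in Math. 569, 1977.

[De2] P. Deligne, *La conjecture de Weil, II*, Publ. Math. IHÉS 52 (1980).

[EM] M. Einsiedler, A. Mohammadi, *A joining classification and a special case of Raghunathan's conjecture in positive characteristic*, arXiv:1010.5490.

[EVW] J. Ellenberg, A. Venkatesh, C. Westerland, *Homological stability for Hurwitz spaces and the Cohen–Lenstra conjecture over function fields*, Ann. of Math. 183 (2016).

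[FKR] G. Forni, A. Kanigowski, M. Radziwiłł, *Horocycle flows at product of two primes*, preprint, 2024.

[Gh] A. Ghosh, *Metric Diophantine approximation over a local field of positive characteristic*, J. Number Theory 124 (2007).

[GL] D. Gaitsgory, J. Lurie, *Weil's conjecture for function fields, I*, Ann. of Math. Studies 199, 2019.

[GT] B. Green, T. Tao, *The Möbius function is strongly orthogonal to nilsequences*, Ann. of Math. 175 (2012).

[Hei] J. Heinloth, *Uniformization of $\mathcal G$-bundles*, Math. Ann. 347 (2010).

[Ho] Q. P. Hồ, *Free factorization algebras and homology of configuration spaces in algebraic geometry*, Selecta Math. 23 (2017).

[K1] N. Katz, appendix to C. Hooley, *On the number of points on a complete intersection over a finite field*, J. Number Theory 38 (1991).

[K2] N. Katz, *Affine cohomological transforms, perversity, and monodromy*, J. Amer. Math. Soc. 6 (1993).

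[K3] N. Katz, *Sums of Betti numbers in arbitrary characteristic*, Finite Fields Appl. 7 (2001).

[KM] D. Kleinbock, G. Margulis, *Flows on homogeneous spaces and Diophantine approximation on manifolds*, Ann. of Math. 148 (1998).

[KT] D. Kleinbock, G. Tomanov, *Flows on $S$-arithmetic homogeneous spaces and applications to metric Diophantine approximation*, Comment. Math. Helv. 82 (2007). Numbering as in arXiv:math/0506510.

[LMY] E. Lindenstrauss, A. Mohammadi, L. Yang, *Polynomially effective equidistribution for unipotent orbits in products of $\mathrm{SL}_2$ factors*, arXiv:2601.09983.

[Mar] G. Margulis, *Problems and conjectures in rigidity theory*, in Mathematics: Frontiers and Perspectives, AMS, 2000.

[Moh] A. Mohammadi, *Measures invariant under horospherical subgroups in positive characteristic*, arXiv:1010.5489.

[MSG] A. Mohammadi, A. Salehi Golsefidy, *Characteristic free measure rigidity for the action of solvable groups on homogeneous spaces*, arXiv:1612.00537.

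[Pr] G. Prasad, *Strong approximation for semi-simple groups over function fields*, Ann. of Math. 105 (1977).

[Saw] W. Sawin, *Square-root cancellation for sums of factorization functions over short intervals in function fields*, Duke Math. J. 170 (2021).

[SS] W. Sawin, M. Shusterman, *Möbius cancellation on polynomial sequences and the quadratic Bateman–Horn conjecture over function fields*, Invent. Math. 229 (2022).

[ST] V. Shende, J. Tsimerman, *Equidistribution on the space of rank two vector bundles over the projective line*, Duke Math. J. 166 (2017).

[SU] P. Sarnak, A. Ubis, *The horocycle flow at prime times*, J. Math. Pures Appl. 103 (2015).

[Tou] J.-C. Tougeron, *Idéaux de fonctions différentiables*, Springer, 1972.
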